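# Global diffusion in the Kepler problem with arbitrarily weak anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the planar anisotropic Kepler problem at negative energy and small anisotropy $\epsilon$. Averaging predicts four regular islands on the sphere of Kepler ellipses. We prove that collision-free orbits nevertheless follow any prescribed itinerary on this sphere, with transition times of the optimal order $1/\epsilon$. Almost every orbit escapes from two of the islands, up to an arbitrarily thin margin. Each of the other two contains an elliptic periodic orbit. It is stable for almost every small $\epsilon$, so the flow is then not ergodic.

---

The planar anisotropic Kepler problem (AKP) [1] has the Hamiltonian
$$
H=\frac12|p|^2-\frac{U(\theta)}{r},\qquad U=(\mu^{-1}\cos^2\theta+\mu\sin^2\theta)^{-1/2},\qquad \mu=1+2\epsilon>1. \tag{1}
$$
All negative energies are equivalent by scaling, and we fix $H=-1/2$. We use only that $U$ is analytic in $(\theta,\epsilon)$, even and $\pi$-periodic in $\theta$, and
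$$
U=1+\epsilon V+O(\epsilon^2),\qquad V=\cos2\theta .
$$
In particular $U'=-2\epsilon\sin2\theta\,(1+O(\epsilon))$. The truncated model $U=1+\epsilon\cos2\theta$ is included.

Gutzwiller and Devaney established symbolic dynamics for $\mu^2>9/8$ [2,3], and the flow near collision is described in [3,4]. Meromorphic non-integrability also holds for weak anisotropy [5], but says nothing about transport. Bai and Zheng [6] derived the averaged system for $\epsilon\to0$ and observed numerically that near-collision orbits cause global diffusion. Stable periodic orbits were found numerically by Broucke [7] and studied further in [8,9]. In this letter we prove global diffusion for every sufficiently small $\epsilon$, determine its fastest time scale, and show that the two pairs of islands have different fates. As far as we know, none of these results has been proved before. The quantum part of [6] is not treated.

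We first recall the averaged picture. Let $L$ be the angular momentum. An apocenter is specified by $(\theta,L)$, and we identify it with the point
$$
(\sqrt{1-L^2}\cos\theta,\ \sqrt{1-L^2}\sin\theta,\ L)
$$
of the sphere of Kepler ellipses. Let $P$ map each apocenter to the next. First-order perturbation theory [6] gives, in $C^1$ on compact subsets of $0<|L|<1$,
$$
P(\theta,L)=(\theta+2\pi\epsilon\,\partial_LF_0,\ L-2\pi\epsilon\,\partial_\theta F_0)+O(\epsilon^2),\qquad
F_0=-\frac{1-|L|}{1+|L|}\cos2\theta . \tag{2}
$$
The level curves of $F_0$ form two islands $F_0>0$ centered on the $y$ axis and two islands $F_0<0$ centered on the $x$ axis. Every closed level curve crosses the equator $L=0$, where (2) fails. The true dynamics is described by three theorems.

**Theorem 1.** *For every $\delta>0$ there are $\epsilon_0,C>0$ with the following property. If $0<\epsilon<\epsilon_0$ and $z_1,z_2,\dots$ are arbitrary points of the sphere, there is an orbit, collision-free for all future time, with apocenters at times $t_1<t_2<\cdots$ such that the $k$-th lies within $\delta$ of $z_k$ and $t_{k+1}-t_k\le C/\epsilon$.*

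The order $1/\epsilon$ is optimal, because $L$ changes by $O(\epsilon)$ per revolution.

**Theorem 2.** *Fix $0<\delta<1$ and let $Y_\delta=\{\cos2\theta\le-\delta,\ |L|\le1-\delta\}$, which contains $\{F_0\ge\delta\}$. For all small $\epsilon$, the orbits of $P$ that stay in $Y_\delta$ for all time form a compact uniformly hyperbolic set. Almost every point of $Y_\delta$ is carried out of $Y_\delta$ by some iterate of $P$.*

Thus no KAM torus or elliptic orbit is confined to $Y_\delta$. The averaged integral $F_0$ drops below $\delta$ along almost every orbit that starts there.

**Theorem 3.** *For all small $\epsilon$ there is a periodic orbit oscillating between two rest points in the directions $\theta=\pm(2\pi+o(1))\epsilon$. Its nontrivial multipliers are $e^{\pm i\gamma}$, with $\gamma^2=(128+o(1))\epsilon$. For almost every small $\epsilon$ it is orbitally stable on the energy surface, and the flow is not ergodic.*

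This orbit appears to be the weak-anisotropy end of the shorter of Broucke's two families.

We begin the proofs by describing one revolution. Its splitting into a torque near apocenter and a precession near pericenter is the idea behind the model map of Touma and Tremaine [10]. Here it must be controlled for the exact flow, arbitrarily close to collision.

Put $dt=r\,ds$, denote $d/ds$ by a dot, and let $w=\dot r$. Then
$$
\ddot r+r=U,\qquad \dot\theta=\frac Lr,\qquad \dot L=U',\qquad w^2+L^2=r(2U-r). \tag{3}
$$
Throughout, $|L|$ stays a fixed distance below $1$. Write $a=\sqrt{U^2-L^2}$ and $U-r+iw=ae^{iu}$. Since $|wL|\le Ur$,
$$
\dot u=1-\frac{U'wL}{ra^2}=1+O(\epsilon).
$$
Hence after an apocenter $\xi$ the radius decreases for an $s$-time $\pi+O(\epsilon)$, ending at a pericenter or a collision. A full revolution takes physical time $2\pi+O(\epsilon)$.

Let $\ell(\xi)$ be the angular momentum at that pericenter, with $\ell=0$ for a collision. This function is continuous, because $r$ is monotone and $L^2\le2Ur$. Maps between sections of the form $w=0$ or $r=\mathrm{const}$ preserve $d\theta\wedge dL$. Colliding orbits cross each small circle $r=r_1$ with $|L|\le C\sqrt{r_1}$, so $\{\ell=0\}$ has zero area.

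By reflection it suffices to study $\ell>0$. Place the pericenter $(\theta_p,\ell)$ at $s=0$, and let $(\theta_\pm,L_\pm)$ be the adjacent apocenters, at $s=s_\pm$. A subscript $0$ denotes the Kepler solution with the same $(\theta_p,\ell)$. Thus $r_0=1-\sqrt{1-\ell^2}\cos s$, which is comparable to $\ell^2+s^2$ for $|s|\le4$. On this interval, variation of constants in (3) gives
$$
\begin{gathered}
r=r_0(1+O(\epsilon)),\qquad w=w_0+O(\epsilon|s|),\qquad L=\ell+O(\epsilon|s|),\\
\theta=\theta_0+O\big(\epsilon\log(2+|s|/\ell)\big).
\end{gathered} \tag{4}
$$
In particular, following $\theta$ continuously,
$$
\theta_\pm=\theta_p\pm\pi+O\big(\epsilon\log(2/\ell)\big). \tag{5}
$$

Now start from an apocenter $(\theta,L)$ and let $(\epsilon,L)\to(0,0)$. The direction changes by $o(1)$ as long as $s$ stays a fixed distance from the adjacent pericenters or collisions. Integrating $\dot L=U'$ gives
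$$
\ell_{\rm next}=L-2\pi\epsilon\sin2\theta+o(\epsilon),\qquad
\ell_{\rm previous}=L+2\pi\epsilon\sin2\theta+o(\epsilon). \tag{6}
$$

Near the pericenter we rescale by $s=\ell\sigma$, $r=\ell^2R$, $L=\ell\Lambda$, and write $\langle\sigma\rangle=1+|\sigma|$. Then
$$
R_{\sigma\sigma}+\ell^2R=U,\qquad \Lambda_\sigma=U',\qquad \theta_\sigma=\Lambda/R, \tag{7}
$$
with $R=1/(U+a)$, $R_\sigma=0$, $\Lambda=1$ and $\theta=\theta_p$ at $\sigma=0$. This problem is smooth at $\ell=0$. For $\epsilon=\ell=0$ its solution is
$$
R_0=\tfrac12(1+\sigma^2),\qquad \theta_0=\theta_p+v,\qquad v=2\arctan\sigma .
$$

We also use the Runge–Lenz vector, written with $p$ as a complex number:
$$
A=Ue^{i\theta}+iLp=e^{i\theta}\Big(U-\frac{L^2}{r}+\frac{iLw}{r}\Big)=ae^{i\beta}.
$$
Equations (3) give $\dot A=iU'p$, and therefore
$$
d\beta=\frac{UU'(\theta)}{a^2}\,d\log r. \tag{8}
$$
Choose $\beta=\theta$ at $s_-$. Put $\vartheta=\theta$ for $s<0$ and $\vartheta=\theta-2\pi$ for $s>0$. The number $Ae^{-i\theta}$ is negative only at the pericenter. Hence $\beta(0)=\theta_p-\pi$, and elsewhere $\beta-\vartheta$ lies in $(-\pi,\pi)$ and has the sign of $Lw$. Moreover
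$$
|\beta-\vartheta|\le C|L|/\sqrt r\le C(\langle\sigma\rangle^{-1}+\epsilon). \tag{9}
$$
Since $d\log R_0=\tan(v/2)\,dv$, the first-order rotation of $A$ in a close passage is $\epsilon$ times
$$
\lim_{\Sigma\to\infty}\int_{-\Sigma}^{\Sigma}V'(\theta_0)\,d\log R_0
=-2\cos2\theta_p\int_{-\pi}^{\pi}\sin2v\,\tan\frac v2\,dv=4\pi\cos2\theta_p. \tag{10}
$$

However small $\epsilon$ is, a sufficiently close passage turns the orbit through a finite angle. The following lemma is a uniform weak-anisotropy version of the behavior found on the collision manifold in [3,4].

**Lemma 1.** *Fix $0<\eta<\pi/4$. For each small $\epsilon$ there is $\ell_*(\epsilon)>0$ such that, for $\theta_-\in[\eta,\pi-\eta]$,*
$$
|\theta_+-2\pi|\le\eta\ \text{ if }\ 0<\ell<\ell_*,\qquad |\theta_++\pi|\le\eta\ \text{ if }\ -\ell_*<\ell<0 .
$$

*Proof.* The second statement is the mirror image of the first. Fix $\Sigma$ so large that (9) is at most $\eta/8$ for $|\sigma|\ge\Sigma$ and small $\epsilon$. Enlarge it so that the integral in (10) is within $1/2$ of its limit. For small $\epsilon$ and $\ell$, smoothness of (7) then gives
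$$
\big|\beta(\Sigma)-\beta(-\Sigma)-4\pi\epsilon\cos2\beta(-\Sigma)\big|\le\epsilon. \tag{11}
$$
Follow either leg $|\sigma|\ge\Sigma$ in the direction of increasing $r$. By (8), $\beta$ cannot leave an interval $|\beta-k\pi|\le\eta/2$, $k\in\mathbb Z$.

We claim that $0\le\beta(\Sigma)\le\pi/2-\epsilon$ implies $|\theta_+-2\pi|\le\eta/2$ when $\ell$ is small enough. At $\sigma=\Sigma$ we have $L>0$, so $\vartheta<\beta$. As long as $\beta\ge\eta/2$, the function $\max(\beta,\vartheta)$ does not increase:

- When $L>0$ it equals $\beta$, which decreases by (8) because $0<\vartheta<\pi/2$.
- When $L<0$ it equals $\vartheta$, which decreases because $\dot\vartheta=L/r$.

During this time $\vartheta$ therefore stays in $[\eta/4,\pi/2-\epsilon]$, and $d\beta/d\log r$ is bounded above by a negative constant independent of $\ell$. Along the leg, $\log r$ increases by $2\log(1/\ell)+O(1)$. So for small $\ell$ the angle $\beta$ enters $[-\eta/2,\eta/2]$ and remains there. The claim follows, since $\beta=\vartheta$ at the apocenter.

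Now let $\theta_-\in[\eta,\pi-\eta]$. The trapping intervals force $\eta/2<\beta(-\Sigma)<\pi-\eta/2$. Apply the claim after reversing time and reflecting $\theta\mapsto\pi-\theta$. It shows that $\beta(-\Sigma)\ge\pi/2+\epsilon$ would give $|\theta_--\pi|\le\eta/2$, which is excluded.

Thus $\beta(-\Sigma)<\pi/2+\epsilon$. If $\beta(-\Sigma)\ge\pi/3$, then (11) lowers $\beta$ by at least $5\epsilon$. In all cases $0\le\beta(\Sigma)\le\pi/2-\epsilon$, and the claim applies. ∎

To obtain global diffusion, we alternate such passages with slow motion along the level curves of $F_0$.

*Proof of Theorem 1.* Call a direction $\theta$ regular if $\sin4\theta\ne0$. The flow of $F_0$ then carries $(\theta,0)$ along an arc $\Gamma_\theta$ in the hemisphere where $L$ has the sign of $-\sin2\theta$. The arc ends at $(\theta^*,0)$, where $\theta^*$ is the mirror image of $\theta$ in the nearest coordinate axis. Its duration is
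$$
T(\theta)=\int_{|\cos2\theta|}^1\frac{2\,dg}{(1+g)^2\sqrt{g^2-\cos^22\theta}} .
$$
This function is analytic and diverges as $\cos2\theta\to0$, so it is not constant on any interval.

The arcs $\Gamma_\theta$ fill a dense subset of the sphere. We can therefore choose a finite family of short closed intervals of regular directions with three properties:

1. For each point $z$ of the sphere there is an interval $I$ such that every $\Gamma_\theta$ with $\theta\in I$ passes within $\delta/2$ of $z$.
2. For all $I,I'$ in the family, $I'$ is disjoint from $I^*$.
3. One interval lies in $(0,\pi/4)$ and another in $(-\pi/4,0)$.

Write $I\to I'$ when $I'$ and $I^*$ lie on the same side of the $x$ axis. By property 3, any interval can be reached from any other in at most two steps.

Fix $\eta<\delta/2$ much smaller than the gaps in property 2 and than the distances of the intervals from the axes. Let $c>0$ be the minimum of $|\sin2\theta|$ on the $\eta$-neighborhoods of all $I$ and $I^*$. An *$I$-path* is a compact path of apocenters on which $\theta$ stays in $I$ and runs from one end to the other, and on which
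$$
|L+2\pi\epsilon\sin2\theta|\le2c\epsilon .
$$

We show that if $I\to I'$, then every $I$-path has a collision-free subpath that is mapped onto an $I'$-path by some $P^n$ with $n\le C/\epsilon$. On the way, each orbit passes within $\eta$ of every point of its arc $\Gamma_\theta$.

By reflection assume that these arcs lie in $L>0$. Put $\ell_j(\xi)=\ell(P^{j-1}\xi)$. By (6), $\ell_1\ge9c\epsilon$ on the $I$-path. Let $N(\xi)$ be the first $j$ with $\ell_j\le c\epsilon$. Fix a small $\rho>0$ and divide the motion into three stages.

While $\ell_j\le\rho$ and the direction is within $\eta$ of $I$, (6) gives $\ell_{j+1}-\ell_j\ge10c\epsilon$. This stage lasts $O(\rho/\epsilon)$ revolutions. By (5), the total change of direction modulo $2\pi$ is at most
$$
\sum_{j\le C\rho/\epsilon}C\epsilon\log\frac{2}{cj\epsilon}=O\big(\rho\log(1/\rho)\big).
$$
So the direction does stay near its initial value.

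In the second stage $L\ge\rho/2$, and (2) is an Euler scheme for the flow of $F_0$ with step $2\pi\epsilon$. For fixed $\rho$ its error tends to zero with $\epsilon$. The flow in the upper hemisphere extends smoothly across the equator, so the error from the first stage is amplified only by a factor independent of $\rho$.

In the third stage the direction is near $\theta^*$, and $\ell_j$ descends from $\rho$ in steps of at least $10c\epsilon$. Until $j=N$, the change of direction obeys the same bound as in the first stage.

Consequently, for small $\rho$ and then small $\epsilon$, the orbit follows $\Gamma_\theta$ within $\eta$, and
$$
2\pi\epsilon N(\xi)=T(\theta)+O\big(\rho\log(1/\rho)\big).
$$
Also, if $\ell_N=c\epsilon$ exactly, then $\ell_{N+1}\le-9c\epsilon$.

Since $T$ is not constant on $I$, the path contains points $\xi',\xi''$ with $N(\xi')\ge N(\xi'')+2$. Set $n=N(\xi')-1$. Move from $\xi'$ toward $\xi''$ and stop at the first point where $\min_{j<n}\ell_j=c\epsilon$. Up to this point $\ell_1,\dots,\ell_n$ are continuous. At this point $\ell_{N+1}\le-9c\epsilon$, which forces $N+1=n$.

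So on some subpath $\ell_n$ runs from $c\epsilon$ to $-c\epsilon$ and stays between these values. There $N=n$, and the direction of $P^{n-1}\xi$ is within $\eta$ of $I^*$.

Suppose that $I^*\subset(0,\pi)$; the other case follows by rotation through $\pi$. Consider the outgoing direction of the $n$-th passage. At the two ends of the subpath it is close to $I^*$, by (5). By Lemma 1 it moves continuously to within $\eta$ of $0$ as $\ell_n$ goes from $c\epsilon$ to its first zero. Starting from the other end, it moves to within $\eta$ of $\pi$.

One of these two sweeps covers $I'$. Restricting to a compact piece of it gives an $I'$-path, by (6). This proves the assertion.

Finally, choose an interval for each $z_k$ by property 1, and insert intermediate intervals where needed. The assertion yields a nested sequence of nonempty compact subpaths. Any point of their intersection has the required orbit. ∎

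Now we turn to the derivative of $P$. Regard $(\theta_\pm,L_\pm)$ as functions of $(\theta_p,\ell)$, and set
$$
\lambda_\pm=\frac{\partial\theta_\pm}{\partial\theta_p},\qquad
n_\pm=\frac1{\lambda_\pm}\frac{\partial L_\pm}{\partial\theta_p},\qquad
m_\pm=\frac1{\lambda_\pm}\frac{\partial\theta_\pm}{\partial\ell}.
$$
Both half-maps preserve area, so
$$
DP=\begin{pmatrix}1&0\\ n_+&1\end{pmatrix}
\begin{pmatrix}\lambda_+/\lambda_-&\lambda_+\lambda_-(m_+-m_-)\\0&\lambda_-/\lambda_+\end{pmatrix}
\begin{pmatrix}1&0\\-n_-&1\end{pmatrix}. \tag{12}
$$
The central estimate is the following. It assumes no relation between $\epsilon$ and $\ell$.

**Lemma 2.** *As $(\epsilon,\ell)\to(0,0)$ with $\ell>0$, uniformly in $\theta_p$, we have $\lambda_\pm>0$, $\log\lambda_\pm=O(\epsilon\log(1/\ell))$, and*
$$
n_\pm=\mp4\pi\epsilon\,(\cos2\theta_\pm+o(1)), \tag{13}
$$
$$
m_+-m_-=-\frac{8\pi\epsilon\cos2\theta_p}{(1+\ell)^3}+(32\pi+o(1))\frac{\epsilon^2}{\ell}. \tag{14}
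$$

The last term is invisible to averaging and dominates for $\ell\ll\epsilon$. Its sign does not depend on $\theta_p$.

*Proof.* We give the estimates for the outgoing leg. The incoming leg follows by time reversal.

*(i) The quantities $\lambda_+$ and $n_+$.* Let a hat denote $\partial/\partial\theta_p$ at fixed $s$. Then
$$
\dot{\hat L}=U''\hat\theta,\qquad \ddot{\hat r}+\hat r=U'\hat\theta,\qquad
\dot{\hat\theta}=\hat L/r-L\hat r/r^2,
$$
with $\hat\theta=1$, $\hat L=\hat w=0$ and $\hat r=O(\epsilon\ell^2)$ at $s=0$. Suppose that on $[0,s]$
$$
\hat\theta>0,\qquad |\dot{\hat\theta}|\le\frac{K\epsilon\,\hat\theta}{\ell+s},\qquad K\epsilon\le\tfrac12. \tag{15}
$$
Then $\hat\theta(s')\le\hat\theta(s)\,[(\ell+s)/(\ell+s')]^{1/2}$ for $s'\le s$. Integration gives
$$
|\hat L|+|\hat w|\le C\epsilon(\ell+s)\hat\theta,\qquad |\hat r|\le C\epsilon(\ell+s)^2\hat\theta,
$$
with $C$ independent of $K$. By (4), this returns (15) with a constant independent of $K$. So for a fixed large $K$, (15) holds along the whole leg.

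For each fixed $s\in(0,\pi)$ we have $\hat\theta(s)/\hat\theta(s_+)\to1$ and $\theta(s)-\theta_+\to0$. The ratio is bounded by $Cs^{-1/2}$. Dominated convergence gives
$$
\frac{\hat L(s_+)}{\hat\theta(s_+)}=\int_0^{s_+}U''(\theta(s))\frac{\hat\theta(s)}{\hat\theta(s_+)}\,ds
=\pi\epsilon\,\big(V''(\theta_+)+o(1)\big).
$$
The variation of $s_+$ is $-\hat w/\dot w=O(\epsilon\hat\theta)$. It changes $\hat\theta$ by $O(\epsilon\hat\theta)$ and $\hat L$ by $O(\epsilon^2\hat\theta)$. This proves (13) and the assertions on $\lambda_\pm$.

*(ii) A Riccati equation for $m_\pm$.* Now let a hat denote any variation within the energy surface, and put
$$
Z=w\hat\theta-L\hat r/r,\qquad W=2U-r .
$$
Then $Z$ is the normal component of a Jacobi field of the Maupertuis metric $(W/r)(dx^2+dy^2)$. This metric has arclength $W\,ds$ and curvature $-(r/2W)\Delta\log W$. Hence
$$
\frac{d}{ds}\frac{\dot Z}{W}=\frac r2(\Delta\log W)\,Z .
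$$
The function $M=\ell\dot Z/(WZ)$ therefore satisfies
$$
M_\sigma=\Phi-WM^2,\qquad
\Phi=-\frac{\ell^2U}{W^2}+\frac1R\Big(\frac{U''}{W}-\frac{2U'^2}{W^2}\Big). \tag{16}
$$
We use this only for $|s|\le1$, where $W\ge1$.

Let $M^\pm$ belong to the variation $(\hat\theta_p,\hat\ell)=(-m_\pm,1)$, which leaves $\theta_\pm$ fixed. At the pericenter, $\ell^2=rW$ and $\hat r=(\ell\hat\ell-rU'\hat\theta_p)/a$. Thus
$$
aZ=\ell U'\hat\theta_p-W\hat\ell,\qquad a\dot Z=(a^2+U'^2)\hat\theta_p-U'W\hat\ell/\ell .
$$
Solving for $m_\pm$ gives
$$
\ell m_\pm=\frac{W(WM^\pm-U')}{a^2+U'^2-WU'M^\pm}\bigg|_{\sigma=0}. \tag{17}
$$

For $\epsilon=0$, $Z$ is proportional to $a+\cos s$, so $M_0=-\ell\sin s/[W(a+\cos s)]=O(\ell)$. The arc from $s=1$ to the apocenter stays away from the origin. Consequently
$$
M^+(1/\ell)=\ell\,g(r,\theta,L,\epsilon)\big|_{s=1},
$$
where $g$ is smooth and is independent of $\theta$ when $\epsilon=0$.

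By (4), this terminal value differs from its Kepler value by $O(\epsilon\ell)$. Also $\Phi-\Phi_0=O(\epsilon\langle\sigma\rangle^{-2})$ and $W-W_0=O(\epsilon)$. Integrate (16) backward from $\sigma=1/\ell$. Gronwall's inequality and continuation show that $M^+$ exists on $[0,1/\ell]$, with
$$
M^+=M_0+O(\epsilon/\langle\sigma\rangle). \tag{18}
$$

*(iii) Uniform smoothness in $\epsilon$.* Let $\alpha=1/10$, and let $\partial$ denote $\partial/\partial\epsilon$ at fixed $(\sigma,\theta_p,\ell)$. We claim that, for $1\le j\le3$ and $0\le\sigma\le1/\ell$,
$$
|\partial^j\theta|+\frac{|\partial^j\Lambda|}{\langle\sigma\rangle}+\frac{|\partial^jR|}{\langle\sigma\rangle^2}
+\langle\sigma\rangle|\partial^jM^+|\le C\langle\sigma\rangle^{j\alpha}. \tag{19}
$$
Argue by induction on $j$, and let $K=\sup|\partial^j\theta|\langle\sigma\rangle^{-j\alpha}$. Since $U'$ and $U''$ are $O(\epsilon)$, the $j$-th derivatives of $U$ and $U'$ along the orbit are $O((1+\epsilon K)\langle\sigma\rangle^{j\alpha})$.

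Integrating (7) gives the bounds on $\Lambda$ and $R$ with the extra factor $1+\epsilon K$. Because $R$ is comparable to $\langle\sigma\rangle^2$ and $\Lambda=O(\langle\sigma\rangle)$,
$$
|\partial^j\theta_\sigma|\le C(1+\epsilon K)\langle\sigma\rangle^{j\alpha-1}.
$$
Hence $K\le C(1+\epsilon K)$, and $K$ is bounded for small $\epsilon$.

Differentiating (16), and using $\ell\le C/\langle\sigma\rangle$, we obtain
$$
(\partial^jM^+)_\sigma=-2WM^+\,\partial^jM^++O(\langle\sigma\rangle^{j\alpha-2}),
$$
with terminal value $O(\ell^{1-j\alpha})$. By (18), the propagator from $\sigma'$ back to $\sigma$ is at most $C(\langle\sigma'\rangle/\langle\sigma\rangle)^{C\epsilon}$. Integration proves (19).

By (17) and (19),
$$
\ell(m_+-m_-)=\epsilon b_1+\epsilon^2b_2+O(\epsilon^3)
$$
uniformly in $\ell$, where $b_1,b_2$ depend on $(\theta_p,\ell)$. Comparing (12) with (2) at fixed $\ell$ gives
$$
b_1=2\pi\ell\,\partial_L^2F_0=-\frac{8\pi\ell\cos2\theta_p}{(1+\ell)^3}.
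$$
It remains to show that $b_2\to32\pi$ as $\ell\to0$.

*(iv) The second-order coefficient.* Subscripts $1,2$ now denote Taylor coefficients in $\epsilon$. By (19), we may let $\ell\to0$ in the integral form of (16), coefficient by coefficient, using dominated convergence. In the limit $M_0=0$, the terminal values vanish, and
$$
W=2U,\qquad \Phi=\frac{\kappa'(\theta)}{2R},\qquad \kappa=U'/U .
$$
Put $G(\sigma)=V'(\theta_0)-V'(\theta_p)$. It vanishes at $\sigma=0$ and at $\sigma=\pm\infty$. Since $d\theta_0=d\sigma/R_0$, we get $M_1^\pm=G/2$, and then
$$
M_2^+(0)-M_2^-(0)=-\int_{\mathbb R}\Phi_2\,d\sigma+\frac12\int_{\mathbb R}G^2\,d\sigma. \tag{20}
$$
By (7), $2\Phi=d\kappa(\theta)/d\sigma-\kappa'(\theta)(\Lambda-1)/R$. Therefore, as $\Sigma\to\infty$,
$$
2\int_{-\Sigma}^{\Sigma}\Phi_2\,d\sigma=\big[V''(\theta_0)\theta_1\big]_{-\Sigma}^{\Sigma}-\int_{-\Sigma}^{\Sigma}\Lambda_1\,dG+o(1). \tag{21}
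$$
Here $\Lambda_1=V'(\theta_p)\sigma+O(\log|\sigma|)$, $\theta_1=O(\log|\sigma|)$ and $G=-2V''(\theta_p)/\sigma+O(\sigma^{-2})$ as $\sigma\to\pm\infty$.

At $\ell=0$ we have $\beta-\vartheta=2\arctan(\Lambda/R_\sigma)$. Its first-order coefficient tends to the same value $2V'(\theta_p)$ at both ends. So (8) and (10) give $\theta_1(\Sigma)-\theta_1(-\Sigma)\to4\pi\cos2\theta_p$. The first term in (21) thus tends to $-16\pi\cos^22\theta_p$.

In the second term, integrate by parts. The boundary values cancel in the limit, leaving
$$
\int G^2\,d\sigma+V'(\theta_p)\lim_{\Sigma\to\infty}\int_{-\Sigma}^\Sigma G\,d\sigma .
$$
The even part of $G$ is $4\sin2\theta_p\sin^2v$, and $\int\sin^2v\,d\sigma=2\pi$. The last product is therefore $-16\pi\sin^22\theta_p$.

Altogether $2\int\Phi_2=-16\pi+\int G^2$, and (20) equals $8\pi$. Finally, (17) gives
$$
\ell(m_+-m_-)=(W/a)^2\,(M^+-M^-)\big|_{\sigma=0}+O(\epsilon^3).
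$$
Since $W/a\to2$ and $M_1^\pm(0)\to0$, we obtain $b_2\to32\pi$. ∎

In the islands around the $y$ axis, the singular term in (14) has the same sign as the averaged term. This produces an invariant cone, in the manner of Wojtkowski [11].

*Proof of Theorem 2.* Let $K_\delta$ be the set of $\xi\in Y_\delta$ for which $P\xi$ is defined and lies in $Y_\delta$. By Lemma 1 with $\eta=\pi/8$, and its rotation through $\pi$, we have $|\ell|\ge\ell_*(\epsilon)$ on $K_\delta$. So $K_\delta$ is compact, and $P$ is smooth near it.

We show that all entries of $DP$ are positive on $K_\delta$. By reflection take $\ell>0$, and fix a small $\rho$ depending on $\delta$.

For $\ell\ge\rho$, positivity follows from (2), because $\partial_L^2F_0>0$ and $\partial_\theta^2F_0<0$ where $\cos2\theta<0$.

For $\ell\le\rho$, (13) gives $n_+>0>n_-$. By (12), it suffices to check that $m_+>m_-$.

- If $\ell\le\epsilon$, the last term of (14) exceeds $31\pi\epsilon$ and dominates the first.
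- If $\epsilon\le\ell\le\rho$, then (5) gives $\cos2\theta_p<0$, and both terms are positive.

By compactness, the entries have a positive lower bound for each fixed $\epsilon$. Since $\det DP=1$, the product of the components of a vector in the positive quadrant grows by a fixed factor greater than $1$. Also, the closed quadrant is mapped into a strictly smaller cone. The cone criterion now gives uniform hyperbolicity. In particular, increasing arcs in the $(\theta,L)$ plane remain increasing and grow exponentially in length while they stay in $K_\delta$. The same holds on $K_{\delta/2}$, which is a neighborhood of $K_\delta$.

Let $\Omega$ be the compact set of points whose forward orbit stays in $Y_\delta$, and suppose that it has positive area. We apply the classical distortion argument (cf. [12]). By Fubini's theorem, some increasing segment contains a density point $\xi$ of its intersection with $\Omega$.

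Fix a small $d>0$. For large $n$, take an arc about $\xi$ whose $n$-th image has length $d$. Its earlier images are exponentially shorter, so all of them lie in $K_{\delta/2}$. Since $P$ is $C^2$ there and preserves a strict cone, these images have bounded curvature, and $P^n$ has bounded distortion on the arc. The proportion of the $n$-th image lying in $\Omega$ therefore tends to $1$. A subsequential limit is an increasing arc of length $d$ contained in $\Omega$.

All iterates of this arc are increasing arcs in one of the two rectangles forming $Y_\delta$. Their lengths are thus bounded, which contradicts exponential growth. So $\Omega$ has zero area. The points that collide before leaving $Y_\delta$ also form a null set, because $\{\ell=0\}$ is null and $P$ preserves area. ∎

In the islands around the $x$ axis, the two terms of (14) have opposite signs. Where the singular one dominates, the shears in (12) can combine into a rotation.

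*Proof of Theorem 3.* Take $\theta_p=\pi$ and $\epsilon^2\le\ell\le100\epsilon^2$. Reflection in the $x$ axis combined with time reversal gives
$$
\theta_-=2\pi-\theta_+,\quad L_-=L_+,\quad \lambda_-=\lambda_+,\quad n_-=-n_+,\quad m_-=-m_+ .
$$
On the outgoing leg, (4) gives
$$
|U'|\le C\epsilon\Big(\frac{\ell}{\ell+s}+\epsilon\log\frac1\epsilon\Big),
$$
and so $L=O(\epsilon^2\log(1/\epsilon))$. Since $\beta(0)=0$, equations (4) and (8) give
$$
\beta(s)=\epsilon\int_0^sV'(\theta_0)\,d\log r_0+O\big(\epsilon^2\log^2(1/\epsilon)\big).
$$
In the variable $\sigma$, the integrand is $O(\langle\sigma\rangle^{-2})$. For $s\ge\sqrt\epsilon$ the integral therefore tends uniformly to $2\pi$, which is half the value in (10). By the first inequality in (9), $\vartheta=(2\pi+o(1))\epsilon$ there, and hence $U'=-(8\pi+o(1))\epsilon^2$.

The interval $s\le\sqrt\epsilon$ contributes $o(\epsilon^2)$ to $\int U'\,ds$. Thus
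$$
L_+=\ell-(8\pi^2+o(1))\epsilon^2,\qquad \theta_+=2\pi+(2\pi+o(1))\epsilon .
$$
By Lemma 2, $\lambda_+\to1$ and $m_+=O(1)$ in this range. So
$$
\partial L_+/\partial\ell=\lambda_+n_+m_++1/\lambda_+=1+o(1).
$$
The equation $L_+=0$ therefore has a unique root in the range. It satisfies $\ell=(8\pi^2+o(1))\epsilon^2$ and is analytic in $\epsilon$ on an interval $(0,\epsilon_0)$.

For this root both apocenters are rest points. Writing $\xi=(\theta_-,0)$, we have $P\xi=-\xi$. As $P$ commutes with $(\theta,L)\mapsto(-\theta,-L)$, it follows that $P^2\xi=\xi$ and $D(P^2)(\xi)=DP(\xi)^2$. Equations (12)–(14) give
$$
\operatorname{tr}DP(\xi)=2+2n_+\lambda_+^2(m_+-m_-)
=2-2\cdot4\pi\epsilon\cdot\frac{32\pi}{8\pi^2}\,(1+o(1))=2-(32+o(1))\epsilon .
$$
The multipliers are thus $e^{\pm i\gamma}$ with $2\cos(\gamma/2)=\operatorname{tr}DP(\xi)$, which gives $\gamma^2=(128+o(1))\epsilon$.

The function $\gamma(\epsilon)$ is analytic and not constant, so $\gamma/2\pi$ is Diophantine for almost every $\epsilon$. An elliptic fixed point of a smooth area-preserving planar map with Diophantine rotation number is Lyapunov stable, without any twist condition [13]. For these $\epsilon$ the orbit has arbitrarily small invariant neighborhoods in the energy surface. The flow is therefore not ergodic with respect to Liouville measure. ∎

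In summary, close passages by the singularity connect all four islands of the averaged AKP at every sufficiently weak anisotropy, and they do so in the shortest possible order of time. Their effect on the linearized motion is the positive shear $32\pi\epsilon^2/|\ell|$. Around the $y$ axis this shear reinforces the averaged one and forces almost every orbit to escape. Around the $x$ axis it produces an elliptic orbit, so the almost-everywhere statement cannot extend to the whole sphere. The fast transitions of Theorem 1 concern specially chosen orbits, and the diffusion time of a typical orbit remains open.
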